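\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Quadratic Class Groups Via Latt\`es Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n$ we construct infinitely many imaginary quadratic
fields whose class group contains $(\Z/n\Z)^3$, and infinitely many
real quadratic fields whose class group contains $(\Z/n\Z)^2$. The
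best ranks previously known for general $n$ were $2$ and $1$, due to
Yamamoto in 1970. It follows that for every prime $p$ there are
infinitely many imaginary quadratic fields with infinite $p$-class
field tower. The ideal classes come from dividing the Poincar\'e
bundle of an elliptic curve by $n$. In an appendix, we obtain
hyperelliptic Jacobians over $\Q$ with three independent rational
points of order $n$.
\end{abstract}

\maketitle

\section{Introduction}
\noindent The \emph{$n$-rank} of a finite abelian group is the largest
$k$ for which the group contains $(\Z/n\Z)^k$. An old problem asks how
large the $n$-rank of the class group $\Cl(K)$ of a quadratic field
$K$ can be. For $n=2$, genus theory shows that it is unbounded. The
Cohen--Lenstra heuristics predict the same for odd $n>1$, but only a
few small ranks have been shown to occur.

Rank three has a special significance. Koch and Venkov proved that if
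$p$ is an odd prime and $K$ is imaginary quadratic of $p$-class rank at
least three, then the Hilbert $p$-class field tower of $K$ is infinite
\cite{KV}. To apply their theorem one needs such a field. Computer
searches supply examples for small $p$ (see \cite{BJSR}), and there are
also computed examples of infinite towers in rank two \cite{AC}. As far
as we know, however, an imaginary quadratic field with infinite
$p$-class field tower was known to exist for only finitely many $p$.

\medskip\noindent
In 1922 Nagell found, for every $n$, infinitely many imaginary
quadratic fields of $n$-class rank at least $1$ \cite{Nagell}. In 1970
Yamamoto reached rank $2$ for imaginary fields and rank $1$ for real
fields \cite{Yamamoto}; the real case is also due to Weinberger
\cite{Weinberger}. Later improvements concern particular values of $n$.
For $n=3$, following work of Craig \cite{Craig}, there are infinite
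families of rank at least $5$ in the imaginary case \cite{LYW} and $4$
in the real case \cite{DyD}. Mestre obtained, for both signatures, rank
$2$ when $n=7$ and rank $3$ when $n=5$ \cite{Mestre83,Mestre92}. For
general odd $n$, Yamamoto's bounds have remained the best known; see
the survey \cite{GL2}.

\medskip\noindent
Levin \cite{Levin} and Gillibert--Levin \cite{GL1} explained such
results geometrically: one finds $n$-torsion line bundles on a
hyperelliptic curve and specializes them to ideal classes by Hilbert's
irreducibility theorem. Yamamoto's fields arise from curves
$y^2=x^{2n}+ax^n+b^2$, which are pullbacks of a conic along
$x\mapsto x^n$.

\medskip\noindent
In this paper we replace $x\mapsto x^n$ by a Latt\`es map, that is, a
map of projective lines induced by multiplication by $n$ on an elliptic
curve. For every odd $n$ this gives rank $3$ for imaginary fields and
rank $2$ for real fields (Theorem \ref{main}). The first bound is new
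for every prime $n\geq 7$, and the second for every prime $n\geq 11$.
We deduce that imaginary quadratic fields with infinite $p$-class field
tower exist for all $p$ (Corollary \ref{towers}).

\section{Analysis of the Pullback}
\noindent We begin by stating two known results. The first will be used
only for Corollary \ref{towers}.

\begin{thm}[Golod--Shafarevich, see \cite{Roquette}; Koch--Venkov \cite{KV}]
\label{GSKV}
Let $K$ be an imaginary quadratic field and $p$ a prime. Suppose that
the $p$-rank of $\Cl(K)$ is at least $5$ if $p=2$, and at least $3$ if
$p$ is odd. Then the $p$-class field tower of $K$ is infinite.
\end{thm}

\begin{thm}[Hilbert irreducibility with approximation; \cite{Ekedahl}, \cite[Ch.~3]{Serre}]
\label{HIT}
Let $X_1,\dots,X_m$ be irreducible curves over $\Q$ with finite maps to
$\PP^1$, and let $S$ be a finite set of places of $\Q$. The set of
$t\in\Q$ over which the fiber of every $X_j$ is the spectrum of a field
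is dense in $\prod_{\ell\in S}\Q_\ell$.
\end{thm}

\noindent For a number field $K$, put
\[\Sel_n(K)=\{a\in K^\times : n\mid \ord_{\mathfrak l}a
\text{ for all finite primes }\mathfrak l\}/K^{\times n}.\]
Sending $a$ to the class of the ideal whose $n$th power is $(a)$ gives
an exact sequence
\begin{equation}
\label{selmer}
1\ra \OO_K^\times/\OO_K^{\times n}\ra \Sel_n(K)\ra \Cl(K)[n]\ra 1 .
\end{equation}
So our task is to construct elements of $\Sel_n(K)$.

Let $E$ be an elliptic curve with origin $O$, and let $\mathcal L$ be
the line bundle of the divisor $(O)$. For morphisms $f,g$ from a
variety $X$ to $E$, define
\[\langle f,g\rangle=(f+g)^*\mathcal L-(f-g)^*\mathcal L\ \in\Pic X .\]
By the theorem of the cube \cite[\S 6]{Mumford}, the class
$(f+g)^*\mathcal L-f^*\mathcal L-g^*\mathcal L$ is additive in each of
$f$ and $g$. Since $\mathcal L$ is symmetric, $\langle f,g\rangle$ is
twice this class, so it too is \emph{biadditive}. When $X$ is a curve
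and $f+g$, $f-g$ are nonconstant, $\langle f,g\rangle$ is the class of
the divisor
\[\Delta(f,g)=(f+g)^*(O)-(f-g)^*(O).\]
The idea is that if $\langle \pi,\varphi\rangle$ is trivial and
$\pi=n\pi_n$, then $\langle \pi_n,\varphi\rangle$ is $n$-torsion.

\medskip\noindent
Here is the precise setting. Let $f_1,f_2,f_3\in\Z[x]$, where $f_1$ has
positive even degree and $f_2,f_3$ are quadratic. Let $N$ be an even
positive integer such that the leading coefficient and the discriminant
of $f_1f_2f_3$ are units in $\Z[1/N]$. Let $Y_{/\Q}$ be the smooth
projective curve with affine equations
\begin{equation}
\label{Y}
u^2=f_1(x),\qquad v^2=f_2(x),\qquad w^2=f_3(x).
\end{equation}
These equations, together with the corresponding ones in the coordinate
$1/x$, define a smooth projective model $\mathcal Y$ of $Y$ over
$\Z[1/N]$ with geometrically connected fibers. Let $\tau$ be the
involution $u\mapsto -u$ and $\rho$ the involution $w\mapsto -w$. Then
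$D=Y/\langle\tau\rangle$ has genus one, and
$B=Y/\langle\tau,\rho\rangle$ is the conic $v^2=f_2(x)$.

\begin{thm}
\label{criterion}
Let $E_{/\Q}$ be an elliptic curve with good reduction outside $N$.
Suppose that $\pi,\varphi_1,\dots,\varphi_k:Y\ra E$ are nonconstant
morphisms over $\Q$ such that:
\begin{itemize}
\item[(A)] $\pi\circ\tau=\pi$, $\pi\circ\rho=-\pi$, and
$\varphi_i\circ\tau=\varphi_i\circ\rho=-\varphi_i$ for all $i$.
\item[(B)] The degrees of $\pi$ and of the $\varphi_i$ are powers of
$2$. For $i\neq j$, some automorphism of $Y$ fixes one of
$\varphi_i,\varphi_j$ and negates the other.
\item[(C)] Some power $e$ of $2$ kills all the classes
$\langle\pi,\varphi_i\rangle\in\Pic Y$.
\item[(D)] There is a point $b_0=(x_0,v_0)\in B(\Q)$ such that $\pi$
maps the points above $b_0$ into $E[2]$, and $f_1(x_0)$ is a nonsquare
in $\Q_\ell$ for every prime $\ell\mid N$.
\end{itemize}
Let $n>1$ be odd and let $r\geq 1$. Then there are infinitely many
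quadratic fields $K$, ramified at $r$ or more primes and with
discriminant of the same sign as $f_1(x_0)$, such that $\Sel_n(K)$
contains $(\Z/n\Z)^k$.
\end{thm}

\noindent The proof rests on three lemmas, in which we keep the
hypotheses of the theorem. Put
\[Y_n=\{(z,R)\in Y\times E:\ \pi(z)=nR\},\]
and let $\pi_n:Y_n\ra E$ be the second projection. We regard maps on
$Y$ also as maps on $Y_n$, so that $n\pi_n=\pi$. The involutions lift
to $Y_n$ by
\[\tau(z,R)=(\tau z,R),\qquad \rho(z,R)=(\rho z,-R).\]
Thus $\pi_n\circ\tau=\pi_n$ and $\pi_n\circ\rho=-\pi_n$. Define
\[C_n=Y_n/\langle\rho\rangle,\qquad B_n=Y_n/\langle\tau,\rho\rangle .\]

\begin{lemma}
\label{geometry}
The curve $Y_n$ is geometrically connected, and over $\Qbar$ it is an
\'etale Galois cover of $Y$ with group $E[n]$. The curve $B_n$ is
isomorphic to $\PP^1_{/\Q}$ and has a rational point $t_0$ above $b_0$.
The curve $C_n$ is the double cover $u^2=f_1(x)$ of $B_n$, and it has
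$2n^2\deg f_1$ branch points.
\end{lemma}

\noindent Proof: The curve $Y_n$ is the fiber product of $\pi$ and
$[n]$. These maps have coprime degrees, so $Y_n$ is geometrically
connected. The rest of the first assertion follows by base change from
$[n]$.

The map $\pi$ factors through $D$, and $D_n=Y_n/\langle\tau\rangle$ is
the pullback of $[n]$ to $D$. Hence $D_n$ is \'etale over $D$ and has
genus one. Since $n$ is odd, $(d,\pi(d))$ is a point of $D_n$ whenever
$d\in D$ and $\pi(d)\in E[2]$. A point $d$ with $w=0$ is fixed by
$\rho$, so $\pi(d)\in E[2]$ by (A), and $(d,\pi(d))$ is a fixed point
of $\rho$ on $D_n$. Therefore $B_n=D_n/\langle\rho\rangle$ has genus
zero. Now let $d$ run over the points of $D$ above $b_0$. By (D), the
points $(d,\pi(d))$ form a Galois-stable $\rho$-orbit on $D_n$. This
orbit is a point $t_0\in B_n(\Q)$, and so $B_n\cong\PP^1$.

The function $u$ is fixed by $\rho$ and negated by $\tau$, so
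$\Q(C_n)=\Q(B_n)(u)$. On $B$, the function $f_1(x)$ has $2\deg f_1$
simple zeros, and its poles have even order. The cover $D_n\ra B$ is
unramified above these zeros. Hence so is $B_n\ra B$, which has degree
$n^2$. This gives the number of branch points. \qed

\medskip\noindent
The maps $\pi_n+\varphi_i$ and $\pi_n-\varphi_i$ are exchanged by
$\tau$, and their sum is nonconstant. So both are nonconstant, and they
have the same degree. The same holds for $\pi\pm\varphi_i$. We may
therefore define divisors of degree zero on $Y_n$ by
\[M_i=\Delta(\pi_n,\varphi_i).\]
By (A) we have $\tau^*M_i=-M_i$ and $\rho^*M_i=M_i$.

\begin{lemma}
\label{independence}
If $\sum m_iM_i$ is principal over $\Qbar$, then $n$ divides every
$m_i$.
\end{lemma}

\noindent Proof: We work over $\Qbar$. Put $\psi=\sum m_i\varphi_i$, so
that $\langle\pi_n,\psi\rangle=0$ on $Y_n$. Let $T\in E$ have order
$n$. Pulling back by the automorphism $(z,R)\mapsto(z,R+T)$ gives
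$\langle\pi_n+T,\psi\rangle=0$, and hence $\langle T,\psi\rangle=0$ on
$Y_n$. In other words, the class
\[\lambda=\langle T,\psi\rangle\in\Pic Y\]
lies in the kernel $H$ of $\Pic Y\ra\Pic Y_n$.

By Kummer theory, $H$ embeds in $\Hom(E[n],\Qbar^\times)$, so
$\#H\leq n^2$. On the other hand, $H$ contains $\pi^*(\Pic^0(E)[n])$,
because $\pi=n\pi_n$. This subgroup has order $n^2$, since
$\pi_*\pi^*=\deg\pi$ is prime to $n$. So it is all of $H$. In
particular $\tau$ acts trivially on $H$. But
$\tau^*\lambda=\langle T,-\psi\rangle=-\lambda$, and $H$ has odd order.
Therefore $\lambda=0$.

Let $\eta\in\Pic^0(E)$ be the class of $(-T)-(T)$, which has order $n$.
Then $\langle T,\varphi_i\rangle=\varphi_i^*\eta$, so we have shown
that
\begin{equation}
\label{relation}
\sum m_i\,\varphi_i^*\eta=0 .
\end{equation}
For $i\neq j$, let $\gamma$ be an automorphism as in (B). On
$\Pic^0(E)$ we have
\[\varphi_{j*}\varphi_i^*=(\varphi_j\circ\gamma)_*(\varphi_i\circ\gamma)^*
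=-\varphi_{j*}\varphi_i^*,\]
so $\varphi_{j*}\varphi_i^*\eta=0$. Applying $\varphi_{j*}$ to
(\ref{relation}) now gives $m_j(\deg\varphi_j)\eta=0$. As
$\deg\varphi_j$ is a power of $2$, it follows that $n\mid m_j$. \qed

\medskip\noindent
The next lemma controls valuations at all primes not dividing $N$,
including those that divide $n$. It requires integral models of $Y$ and
$E$, but none of $Y_n$.

\begin{lemma}
\label{functions}
There are functions $\alpha_1,\dots,\alpha_k\in\Q(C_n)^\times$ with the
following properties.
\begin{itemize}
\item[(i)] The divisor of $\alpha_i$ on $Y_n$ is $2enM_i$, and
$\alpha_i\circ\tau=1/\alpha_i$.
\item[(ii)] For all but finitely many $z\in Y_n(\Qbar)$, and every
prime $\mathfrak l\nmid N$ of the field $\Q(z)$, the integer
$\ord_{\mathfrak l}\alpha_i(z)$ is divisible by $n$.
\end{itemize}
\end{lemma}

\noindent Proof: Let $\mathcal E$ be the N\'eron model of $E$ over
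$\Z[1/N]$, an abelian scheme, and let $\mathbf O$ be its zero section.
By the N\'eron mapping property, $\pi$ and the $\varphi_i$ extend to
morphisms $\mathcal Y\ra\mathcal E$.

Both $\mathcal Y$ and $\mathcal E\times\mathcal E$ are smooth over
$\Z[1/N]$ with irreducible fibers. On either scheme, then, every
vertical divisor is the divisor of a rational number. Consequently a
divisor which is principal on the generic fiber is principal. By (C),
there are functions $g_i$ on $\mathcal Y$ with
\[\dv g_i=e\big((\pi+\varphi_i)^*\mathbf O-(\pi-\varphi_i)^*\mathbf O\big).\]
Let $p_1,p_2$ be the projections of $\mathcal E\times\mathcal E$, and
put $Z_m=(mp_1+p_2)^*\mathbf O-(mp_1-p_2)^*\mathbf O$. Since
$\langle np_1,p_2\rangle=n\langle p_1,p_2\rangle$ on $E\times E$, there
is a function $F$ on $\mathcal E\times\mathcal E$ with
\[\dv F=Z_n-nZ_1 .\]
The image of $(\pi_n,\varphi_i)$ is not contained in the support of
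this divisor, so we may define
\[\beta_i=g_i\,/\,F(\pi_n,\varphi_i)^e\ \in\Q(Y_n)^\times .\]
Its divisor on $Y_n$ is
\[e\Delta(\pi,\varphi_i)-e\big(\Delta(n\pi_n,\varphi_i)-nM_i\big)=enM_i .\]

Let $z\in Y_n(\Qbar)$, and put $L=\Q(z)$, $P=\pi_n(z)$ and
$Q=\varphi_i(z)$. Excluding finitely many $z$, we may assume that none
of the points $P\pm Q$, $nP\pm Q$ is $O$. By properness, the points $P$
and $Q$ and the image of $z$ in $Y$ extend to $\OO_L[1/N]$-points of
$\mathcal E$ and $\mathcal Y$. Fix a prime $\mathfrak l\nmid N$ of $L$.
For $R\in E(L)\setminus\{O\}$, let $\delta(R)\in\Z$ be the multiplicity
of $\mathfrak l$ in $R^*\mathbf O$. Pulling back the divisors of $g_i$
and $F$, we get
\begin{align*}
\ord_{\mathfrak l}g_i(z)&=e\big(\delta(nP+Q)-\delta(nP-Q)\big),\\
\ord_{\mathfrak l}F(P,Q)&=\delta(nP+Q)-\delta(nP-Q)
-n\big(\delta(P+Q)-\delta(P-Q)\big).
\end{align*}
Hence
$\ord_{\mathfrak l}\beta_i(z)=en\big(\delta(P+Q)-\delta(P-Q)\big)$,
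which is divisible by $n$.

Finally, put $\alpha_i=\beta_i/(\beta_i\circ\tau)$. Since
$\rho^*M_i=M_i$, the function $\beta_i\circ\rho$ is a constant multiple
of $\beta_i$. As $\rho$ commutes with $\tau$, it follows that
$\alpha_i$ is fixed by $\rho$ and so lies in $\Q(C_n)$. Property (i)
follows from $\tau^*M_i=-M_i$. Property (ii) follows from the
calculation above, applied to $z$ and to $\tau z$. \qed

\medskip\noindent
Proof of Theorem \ref{criterion}: Choose a coordinate $t$ on $B_n$
which is finite at $t_0$. By Lemma \ref{geometry}, $f_1(x(t))$ is a
square in $\Q(t)$ times a nonconstant separable polynomial $G\in\Z[t]$.
For all but finitely many $t\in\Q$, the fiber of $C_n$ over $t$ is the
spectrum of the quadratic algebra
\[K_t=\Q\big(\sqrt{f_1(x(t))}\big)=\Q\big(\sqrt{G(t)}\big),\]
and the $\alpha_i$ specialize to elements $a_i\in K_t^\times$. These
have norm $1$, by Lemma \ref{functions}(i). We impose three conditions
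on $t$.

First, for $m=(m_1,\dots,m_k)$ write $\alpha^m=\prod\alpha_i^{m_i}$ and
$a^m=\prod a_i^{m_i}$. Let $p$ be a prime dividing $n$. If $\alpha^m$
is a $p$th power in $\Q(C_n)$, then $(2en/p)\sum m_iM_i$ is principal,
and Lemma \ref{independence} shows that $p$ divides every $m_i$. So for
each nonzero $m\in\{0,\dots,p-1\}^k$, the equation $X^p=\alpha^m$
defines an irreducible cover of $C_n$. We require that for each of
these finitely many covers, the fiber over $t$ be the spectrum of a
field. Discarding finitely many $t$, we conclude that $K_t$ is a field
and that
\begin{equation}
\label{notpower}
a^m\in K_t^{\times p}\ \Longrightarrow\ m\equiv 0\pmod p
\qquad\text{for every prime }p\mid n .
\end{equation}

Second, we require $t$ to be so close to $t_0$, in $\R$ and in
$\Q_\ell$ for each $\ell\mid N$, that $f_1(x(t))$ lies in the same
local square class as $f_1(x_0)$. Then the discriminant of $K_t$ has
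the desired sign. By (D), no prime dividing $N$ splits in $K_t$.

Third, there are infinitely many primes $q$ modulo which $G$ has a
simple root. Choose $r$ of them, all greater than $3N$. For each, we
require that $\ord_qG(t)=1$. This is a nonempty open condition on
$t\in\Q_q$, and it forces $q$ to ramify in $K_t$. In particular
$K_t\neq\Q(\sqrt{-3})$, so $K_t$ contains no nontrivial root of unity
of odd order.

By Theorem \ref{HIT}, infinitely many $t\in\Q$ satisfy all three
conditions. Take one which avoids the finitely many exceptions in Lemma
\ref{functions}(ii), and put $K=K_t$.

We claim that $a_i\in\Sel_n(K)$. Let $\mathfrak l$ be a prime of $K$.
If $\mathfrak l\mid N$, then $\mathfrak l$ is fixed by conjugation and
$a_i$ has norm $1$, so $\ord_{\mathfrak l}a_i=0$. If
$\mathfrak l\nmid N$, apply Lemma \ref{functions}(ii) to a point $z$ of
$Y_n$ above $t$. Since $[\Q(z):K]\leq 2$, we find that $n$ divides
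$2\ord_{\mathfrak l}a_i$, and hence $\ord_{\mathfrak l}a_i$. This
proves the claim.

It remains to show that the homomorphism $(\Z/n\Z)^k\ra\Sel_n(K)$ given
by $m\mapsto a^m$ is injective. If it is not, its kernel contains an
element $(n/p)m$, with $p\mid n$ prime and $m\not\equiv 0\pmod p$. Then
$(a^m)^{n/p}=c^n$ for some $c\in K^\times$. So $a^m/c^p$ is a root of
unity of odd order, and must be $1$. This contradicts
(\ref{notpower}).

Since the primes $q$ may be taken arbitrarily large, we obtain
infinitely many fields $K$. \qed

\medskip\noindent
In Section 3 we verify the hypotheses of Theorem \ref{criterion} with
$k=3$ in two examples, one for each sign of $f_1(x_0)$. They yield the
main theorem.

\begin{thm}
\label{main}
Let $n$ be an odd positive integer and let $r\geq 0$.
\begin{itemize}
\item[(a)] There are infinitely many imaginary quadratic fields whose
class group contains $(\Z/n\Z)^3\times(\Z/2\Z)^r$.
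\item[(b)] There are infinitely many real quadratic fields whose class
group contains $(\Z/n\Z)^2\times(\Z/2\Z)^r$.
\end{itemize}
\end{thm}

\noindent Proof: We may assume that $n>1$. Apply Theorem
\ref{criterion}, with $r+2$ in place of $r$, to Examples 1 and 2 below.
By genus theory, the resulting fields have $2$-class rank at least $r$.
In Example 1 the fields are imaginary. Discarding $\Q(\sqrt{-3})$, the
first term of (\ref{selmer}) is trivial, which gives (a). In Example 2
the fields are real, so the first term of (\ref{selmer}) is cyclic. A
cyclic subgroup of $(\Z/n\Z)^3$ lies in a direct summand isomorphic to
$\Z/n\Z$, so the quotient by it contains $(\Z/n\Z)^2$. This gives (b).
\qed

\begin{cor}
\label{towers}
For every prime $p$, infinitely many imaginary quadratic fields have
infinite $p$-class field tower. More generally, given a finite set
$\Sigma$ of primes, there are infinitely many imaginary quadratic
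fields whose $p$-class field tower is infinite for all $p\in\Sigma$.
\end{cor}

\noindent Proof: In Theorem \ref{main}(a), let $n$ be the product of
the odd primes in $\Sigma$ and let $r=5$. Then apply Theorem
\ref{GSKV}. \qed

\section{Examples}
\noindent In both examples $Y$ is the curve (\ref{Y}). We write $(s,y)$
for Weierstrass coordinates on an elliptic curve. Since $x$ has degree
$8$ on $Y$, a map from $Y$ whose $s$-coordinate is a rational function
of degree $d$ in $x$ has degree $4d$.

\medskip\noindent
\textbf{Example 1} (imaginary fields): Take $N=30$ and
\[f_1=-(x-5)(x-25),\qquad f_2=-(x+5)(x+25),\qquad f_3=-(x^2+15).\]
The differences between the numbers $\pm5,\pm25$ are units in
$\Z[1/30]$. So are $f_3(\pm5)=-40$, $f_3(\pm25)=-640$ and the
discriminant $-60$ of $f_3$. Hence $N$ is admissible. Besides the sign
changes of $u$, $v$ and $w$, the curve $Y$ has the involution
\[\mu:(x,u,v,w)\mapsto(-x,v,u,w).\]

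Write $E_{a,b}$ for the curve $10y^2=s(s^2+as+b)$, and recall that
there is a $2$-isogeny $E_{a,b}\ra E_{-2a,\,a^2-4b}$ over $\Q$. We
shall use
\begin{align*}
E&:\ 10y^2=s(s^2-7s+16),\\
E'&:\ 10y^2=s(s+1)(s+16),\\
E''&:\ 10y^2=s(s+16)(s+25).
\end{align*}
The curve $E$ has good reduction outside $30$. Replacing $s$ by $s-1$
identifies $E'$ with $E_{14,-15}$. This curve is $2$-isogenous to
$E_{-28,256}$, which becomes $E$ on replacing $(s,y)$ by $(4s,8y)$.
Also $E'=E_{17,16}$ is $2$-isogenous to $E_{-34,225}$, which becomes
$E''$ on replacing $s$ by $s+25$. So there are isogenies $h':E'\ra E$
and $h'':E''\ra E$ over $\Q$, of degrees $2$ and $4$.

Define maps from $Y$ to $E$, $E'$ and $E''$ respectively by
\begin{align*}
\pi&=\left(\frac{x+25}{x+5},\ \frac{vw}{(x+5)^2}\right),\\
\psi'&=\left(-\frac{x^2+15}{40},\ \frac{uvw}{800}\right),\\
\psi''&=\left(-\frac{125(x^2+15)}{8x^2},\ \frac{75\,uvw}{32x^3}\right).
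\end{align*}
That $\pi$ lands on $E$ follows from the identity
\[(x+25)^2-7(x+25)(x+5)+16(x+5)^2=10(x^2+15).\]
For the other two maps, use $(uvw)^2=-(x^2+15)(x^2-25)(x^2-625)$
together with
\[s+1=-\frac{x^2-25}{40},\qquad s+16=-\frac{x^2-625}{40}\]
in the case of $\psi'$, and
\[s+25=\frac{75(x^2-25)}{8x^2},\qquad s+16=\frac{3(x^2-625)}{8x^2}\]
in the case of $\psi''$. Now put
\[\varphi_1=\pi\circ\mu=\left(\frac{x-25}{x-5},\ \frac{uw}{(x-5)^2}\right),
\qquad \varphi_2=h'\circ\psi',\qquad \varphi_3=h''\circ\psi''.\]

Condition (A) can be read off from the formulas. The degrees of
$\pi,\varphi_1,\varphi_2,\varphi_3$ are $4,4,16,32$. The involution
$v\mapsto-v$ fixes $\varphi_1$ and negates $\varphi_2$ and $\varphi_3$,
while $\mu$ fixes $\varphi_2$ and negates $\varphi_3$. So (B) holds.

For (C), suppose that a finite group $\Gamma$ of automorphisms of $Y$
fixes a divisor $\Delta$ of degree zero, and that $Y/\Gamma$ has genus
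zero. Then $\#\Gamma\cdot\Delta$ is the pullback of a divisor of degree
zero on $Y/\Gamma$, so it is principal. Note also that
$\Delta(\pi,\varphi_i)$ is fixed by any automorphism which negates both
$\pi$ and $\varphi_i$, and by any automorphism which exchanges them.

For $i=2,3$, let $\Gamma$ be generated by $v\mapsto-v$ and
$w\mapsto-w$. Each generator negates both $\pi$ and $\varphi_i$, and
the quotient is the conic $u^2=f_1(x)$. For $i=1$, let $\Gamma$ be
generated by $w\mapsto-w$, by $(u,v)\mapsto(-u,-v)$ and by $\mu$. The
first two generators negate both $\pi$ and $\varphi_1$, and the third
exchanges them. This group has order $8$, so its fixed field is
$\Q(x^2,uv)$. That field has genus zero, because
\[(uv)^2=(x^2-25)(x^2-625).\]
So (C) holds with $e=8$.

Finally, take $b_0=(-5,0)$. Above this point $\pi$ takes the value $O$.
We have $f_1(-5)=-3\cdot10^2$, which is negative and is a nonsquare in
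$\Q_2$, $\Q_3$ and $\Q_5$. So (D) holds.

\medskip\noindent
\textbf{Example 2} (real fields): Take $N=6$ and
\[f_1=3(2x^2+1)(x^2+2),\qquad f_2=x^2+1,\qquad f_3=1-x^2 .\]
The squares of the roots of $f_1f_2f_3$ are $-\frac12,-2,-1,1$. These
numbers and their differences are units in $\Z[1/6]$, so $N$ is
admissible. Let $E$ be the curve $y^2=s^3-s$, and put
\begin{align*}
\pi&=\left(\frac{x^2+1}{1-x^2},\ \frac{2xv}{w^3}\right),&
\varphi_1&=\left(\frac{2x^2+1}{1-x^2},\ \frac{xu}{w^3}\right),\\
\varphi_2&=\left(\frac{3(x^2+1)}{1-x^2},\ \frac{2vu}{w^3}\right),&
\varphi_3&=\left(\frac{x^2+2}{1-x^2},\ \frac{u}{w^3}\right).
\end{align*}
These maps land on $E$, since for them the pair $w^2(s-1),\ w^2(s+1)$
is respectively
\[(2x^2,\ 2),\quad(3x^2,\ x^2+2),\quad(4x^2+2,\ 2x^2+4),\quad(2x^2+1,\ 3).\]
Condition (A) is clear, and all four maps have degree $8$. The
involution $x\mapsto-x$ negates $\varphi_1$ and fixes $\varphi_2$ and
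$\varphi_3$, while $v\mapsto-v$ negates $\varphi_2$ and fixes
$\varphi_3$. So (B) holds.

For (C), we show that the divisor $\Delta(\pi,\varphi_i)$ is zero. We
have
\begin{equation}
\label{affine}
s\circ\varphi_i-s_i=c_i\,(s\circ\pi-s_i),
\end{equation}
where $(s_1,s_2,s_3)=(1,0,-1)$ and
$(c_1,c_2,c_3)=(\frac32,3,\frac32)$. Let $z\in Y(\Qbar)$ be a point
with $\varphi_i(z)=\pm\pi(z)$. By (\ref{affine}), the common
$s$-coordinate is $s_i$ or $\infty$. So $\pi(z)$ and $\varphi_i(z)$ are
the same point $T\in E[2]$.

Let $\zeta$ be a local parameter at $O$. The function $s-s_i$ (or
$1/s$, if $T=O$) has a double zero at $T$. Hence (\ref{affine}) shows
that $\zeta(\varphi_i-T)/\zeta(\pi-T)$ takes at $z$ a value $\kappa$
with $\kappa^2=c_i^{\pm1}\neq1$. Now
$\pi\pm\varphi_i=(\pi-T)\pm(\varphi_i-T)$, and the formal group law is
additive to first order. So $\zeta(\pi\pm\varphi_i)/\zeta(\pi-T)$ takes
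the nonzero value $1\pm\kappa$ at $z$. Thus $z$ has the same
multiplicity in $(\pi+\varphi_i)^*(O)$ as in $(\pi-\varphi_i)^*(O)$,
and (C) holds with $e=1$.

Finally, take $b_0=(0,1)$. Above this point $\pi$ takes the value
$(1,0)\in E[2]$. We have $f_1(0)=6$, which is positive and is a
nonsquare in $\Q_2$ and $\Q_3$. So (D) holds.

\section{Some Remarks}
\noindent Several ingredients of the proof have a history. The passage
from torsion line bundles to ideal classes, through (\ref{selmer}) and
Hilbert irreducibility, is the method of \cite{Levin} and \cite{GL1}.
The specialization theorem for hyperelliptic curves in \cite{GL1}
assumes a rational Weierstrass point. Our curves have none, and
condition (D) and Lemma \ref{functions} take its place. The pairing
$\langle\ ,\ \rangle$, evaluated at integral points, is essentially the
class group pairing of Mazur and Tate \cite{MT}; Buell \cite{Buell} and
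Soleng \cite{Soleng} gave related explicit maps from elliptic curves to
quadratic class groups.

Conditions (A) and (B) make the $\varphi_i$ independent points on a
single quadratic twist of $E$ over the function field of $B$. In
Example 2 these points are obtained from linear substitutions, as in
the rank three twists of Rubin and Silverberg \cite{RS}. In Example 1,
the maps $\psi'$ and $\psi''$ come from Jacobi's classical splitting of
a genus two curve defined by an even sextic. Mestre's construction for
$n=5$ \cite{Mestre92} also uses three maps to elliptic curves, but it
takes its torsion from the elliptic curves themselves. Here no rational
$n$-torsion on $E$ is needed, which is why one curve $E$ serves for all
odd $n$.

\medskip\noindent
We have used the oddness of $n$ throughout, in particular to lift $b_0$
to a rational point of $B_n$. Theorem \ref{main} covers every modulus
not divisible by $4$, but says nothing about $4$-ranks. Nor does it
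show that the $n$-rank is unbounded. That would follow from examples
with $k$ arbitrarily large, and we know of none with $k=4$. Even one
such example with $f_1(x_0)>0$ would be useful. Schoof extended the
theorem of Koch and Venkov to real quadratic fields \cite{Schoof}, so
it would give the real analogue of Corollary \ref{towers}.

\section*{Appendix: Torsion on the Jacobian of $C_n$}
\noindent Gillibert and Levin ask how large the $n$-rank of the
rational torsion of a hyperelliptic Jacobian over $\Q$ can be, and they
record $2$ as the best lower bound known for general $n$
\cite[\S 1.3]{GL2}. The curves $C_n$ improve this bound for odd $n$.

\begin{thm}
For every odd $n>1$ there is a double cover of $\PP^1_{/\Q}$ of genus
$2n^2-1$ whose Jacobian has a group of rational points isomorphic to
$(\Z/n\Z)^3$.
\end{thm}

\noindent Proof: Take the curve $C_n$ of Example 1. By Lemma
\ref{geometry} it is a double cover of $\PP^1$ with $4n^2$ branch
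points, so its genus is $2n^2-1$. The divisor of $\alpha_i$ on $C_n$
pulls back to $2enM_i$ on $Y_n$, and the ramification indices of
$Y_n\ra C_n$ are at most $2$. Since $n$ is odd, $\dv\alpha_i=nA_i$ for
a $\Q$-rational divisor $A_i$ of degree zero on $C_n$, whose pullback
to $Y_n$ is $2eM_i$. The classes of $A_1,A_2,A_3$ are killed by $n$. If
$\sum m_iA_i$ is principal, then Lemma \ref{independence} gives
$n\mid 2em_i$, and hence $n\mid m_i$, for each $i$. \qed

\end{document}
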